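\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Exponentially small splitting of separatrices for arbitrary analytic fast perturbations: a lower bound and a resonant Melnikov formula}
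\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider rapidly and periodically forced Hamiltonian systems of one degree of freedom which are analytic near a homoclinic loop of the averaged system. We impose no smallness condition, no nondegeneracy condition and no hypothesis on the complex singularities. We prove that the separatrices either coincide for all small $\eps$, or split by at least $e^{-C/\eps}$ for most $\eps$. Thus Neishtadt's upper bound is optimal, up to the constant in the exponent, for every analytic system whose separatrices split at all. We also prove that the first harmonic of the splitting is the Melnikov integral of an effective perturbation. The Taylor coefficients of this perturbation are Birkhoff coefficients of the saddle at the complex values of $\eps$ where it is resonant. As applications, we identify the exponent of the splitting for perturbations with arbitrary singularities, for almost every amplitude, and we exclude coincidence for entire maps and for a large class of forced pendulums.
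\end{abstract}

\section{Introduction}\label{sec:intro}

When an analytic system with a homoclinic loop is forced at high frequency, the loop usually breaks by an amount that no order of perturbation theory detects. The basic setting is a Hamiltonian of one degree of freedom
\begin{equation}\label{eq:Ham}
H\left(z,\frac t\eps;\eps\right),\qquad z=(x,y),
\end{equation}
which is $2\pi$-periodic in $\tau=t/\eps$, and whose average is, up to $\OO(\eps)$, a Hamiltonian $H_0$ with a homoclinic orbit $\ga(u)$ to a saddle. This covers the systems $H_0+\mu\eps^\eta H_1$ with $\eta\geq0$, and also exact area-preserving maps close to the identity.

The problem goes back to Poincar\'e \cite{Poi99}; see \cite{GL01} for a survey. Upper bounds are known in full generality. Neishtadt \cite{Nei84} proved that the splitting is $\OO(e^{-c/\eps})$, and $c$ was related to the analyticity strip of $\ga$ in \cite{FS90,Fon95}. Lower bounds have come from asymptotic formulas
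\[
\Ar(\eps)\sim\Theta\,\eps^qe^{-a/\eps}
\]
for the area of the lobes, either in concrete models \cite{Laz84,HMS88,DS92,Tre97,Gel99,BSM23} or in classes of systems \cite{DS97,Gel97,GB08,BFGS12} (see also the recent paper \cite{BGM26}). Such formulas need two ingredients. The complex singularities must be of an explicit type, so that the invariant manifolds can be approximated near them. Moreover $\Theta$, which is a Melnikov coefficient or a Stokes constant, must be nonzero. The general result of \cite{BFGS12} concerns algebraic and trigonometric polynomials, and its authors regard arbitrary analytic systems as out of reach.

Guardia and Seara \cite{GS12} went beyond entire perturbations by studying
\begin{equation}\label{eq:GS}
\ddot x=\sin x+\mu\eps^\eta\frac{\sin x}{(1+\al\sin x)^2}\sin\frac t\eps .
\end{equation}
For fixed $\al\in(0,1)$ and $\eta>1$, they proved that $a$ is the height of the first pole of the perturbation along the separatrix, and they expected similar behavior in general. They also showed that polynomial truncations give the wrong size. The general case therefore cannot be reached by approximation.

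Our goal is to treat all analytic systems \eqref{eq:Ham}. To our knowledge, it was not even known whether their splitting can be nonzero and yet smaller than every exponential. We prove the following.
\begin{itemize}
\item This cannot happen. Either the separatrices coincide for all small $\eps$, or $\Ar(\eps)\geq e^{-C/\eps}$ for most $\eps$. The exponent $a$ obeys a universal bound, which is attained.
\item The first harmonic of the splitting is a Melnikov integral, for forcing of any size. The integrand is built from Birkhoff normal forms at the saddle, and no inner equation is involved.
\item For $H_0+\mu\eps^\eta H_1$, with any $\eta\geq0$, the exponent is the height of the first singularity along the separatrix, whatever its nature, provided it appears in the first harmonic. This holds for all $\mu$ outside a set of Hausdorff dimension zero.
\item Coincidence is impossible for entire maps, and for pendulums $\ddot x=G(x,t/\eps)\sin x$ with $G>0$ depending on time (for at least one of the two separatrices).
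\end{itemize}
We do not treat quasiperiodic forcing, and we do not claim the lower bound for every small $\eps$.

Section \ref{sec:Main} contains the statements. Section \ref{sec:HJ} sets up the Hamilton-Jacobi equation. Section \ref{sec:Proof} proves the two general theorems, and Section \ref{sec:Appl} proves the applications.

\subsection{Heuristics on the role of complex frequencies}

Let $\Om\approx1/\eps$ and let $g(u)$ be a harmonic of the perturbation evaluated along $\ga$. At first order, the splitting is $\hat g(\Om)=\int g(u)e^{i\Om u}du$. One usually estimates this integral from the singularities of $g$. We use the saddle instead. Analyticity there gives $g=\sum g_ne^{-nu}$ for large $\Re u$. Hence $\hat g$ continues to the lower half-plane, with simple poles at $\Om=-in$ and at most exponential growth away from them. By Carlson's theorem, such a function cannot decay too fast on the real axis. It is also determined by its residues, as in Ramanujan's master theorem.

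The true splitting has no evident continuation of this kind, because for $\Om$ far from the real axis the two manifolds cannot be continued to a common section. We therefore introduce a third solution of the Hamilton-Jacobi equation. Its positive harmonics are integrated from the unstable end of $\ga$, and its negative harmonics from the stable end. It exists for $\Om$ in a sector of opening larger than $\pi$. Its expansion at the stable end contains a term $M_1(\Om)e^{i(\tau-\Om u)}$. We show that $M_1$ has the properties of $\hat g$ just described, and that it measures the splitting when $\Om$ is real.

Complex values of the frequency have been used for a model splitting problem in \cite{Sau95} and for invariant curves in \cite{CMS14}. The Hamilton-Jacobi approach and the straightening of Section \ref{sec:Straight} follow \cite{Sau01,GS12}.

\section{The size of the splitting and its Melnikov formula}\label{sec:Main}

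The phase space is $\RR^2$ or $\TT\times\RR$, with $\TT=\RR/2\pi\ZZ$. We write $f^{[j]}$ for the Fourier coefficients in $\tau$, and $\langle f\rangle=f^{[0]}$. We assume:
\begin{itemize}
\item[(H1)] $H_0$ is real-analytic and has a saddle at the origin, with a homoclinic orbit $\ga(u)$. We normalize $H_0(0)=0$ and scale time so that the eigenvalues are $\pm1$.
\item[(H2)] $H(z,\tau;\eps)$ is $C^\infty$ in $\tau\in\TT$. It is holomorphic for $z$ in a complex neighborhood of the closure of $\ga(\RR)$ and for $\eps$ in a small disc slit along the negative imaginary axis. There, $H$ and each of its $\tau$-derivatives are bounded, and $\langle H\rangle=H_0+\OO(\eps)$. Finally, $H$ is real for real $z$ and $\eps>0$.
\end{itemize}
The slit allows factors $\eps^\eta$. On the cylinder we also allow a term $c(\tau;\eps)x$ with $\langle c\rangle=0$, as in \eqref{eq:GS}.

Let $a_0\in(0,\pi]$ be the supremum of the $b\in(0,\pi)$ such that $\ga$ is holomorphic on $|\Im u|\leq b$ and (H2) holds near the closure of the image of this strip.

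For small $\eps>0$ the period map has a saddle near the origin. Consider the arcs of its unstable and stable curves which follow $\ga((-\infty,1])$ and $\ga([-1,\infty))$. Their common points near $\ga([-1,1])$ are the \emph{primary} homoclinic points. We define $\Ar(\eps)$ as the largest absolute value of the algebraic area enclosed by the two arcs between two primary points. This quantity is a symplectic invariant, and it vanishes exactly when the separatrices coincide. If there are just two primary homoclinic orbits, it is the area of a lobe.

\begin{remark}\label{rem:maps}
A map with analytic generating function $xY+hG(x,Y;h)$ is a period map of this type, with $\eps=h/2\pi$ and $H_0=G(\cdot\,;0)$. To see this, use the isotopy generated by $xY+h\chi(\tau)G$, where $\chi$ goes smoothly from $0$ to $1$ on $[0,2\pi]$ and is constant near the ends.
\end{remark}

\subsection{A lower bound for every analytic system}

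\begin{theorem}\label{th:Main}
Assume (H1) and (H2). Then exactly one of the following holds.
\begin{itemize}
\item[(A)] The separatrices coincide for all small $\eps>0$.
\item[(B)] There is an integer $m\geq1$ such that $a=-\limsup_{\eps\to0^+}\eps\log\Ar(\eps)$ satisfies
\[
ma_0\leq a\leq m(2\pi-a_0).
\]
If $H$ is independent of $\eps$ and even in $\tau$, then also $a\leq m\pi$. Moreover, there is $C>0$ such that, for all large $R$, the function $\omega\mapsto\Ar(1/\omega)$ has at most $CR$ zeros in $[R,2R]$ and
\begin{equation}\label{eq:logint}
\int_R^{2R}\left|\log\Ar(1/\omega)\right|d\omega\leq CR^2 .
\end{equation}
\end{itemize}
\end{theorem}

By \eqref{eq:logint}, for every $\de>0$ the bound
\[
\Ar(\eps)\geq e^{-C/(\de\eps)}
\]
holds for all $1/\eps\in[R,2R]$ outside a set of measure $\de R$. Whenever $\Ar(\eps)\neq0$ the two curves cross topologically, so the entropy is positive \cite{BW95}.

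\begin{remark}
The integer $m$ is the order of the first harmonic present in the splitting. It cannot be omitted, since replacing $\tau$ by $m\tau$ in $H$ multiplies $a$ by $m$. The bounds on $a$ are attained. Indeed, if $H_0=y^2/2-x^2/2+x^3/3$ and $H$ is polynomial in $z$, then $a_0=\pi$, and (B) gives $a=m\pi$.
\end{remark}

\subsection{The resonant Melnikov function}

Let $\Om=\Om(\eps)$ be defined by writing the multipliers of the saddle as $e^{\pm2\pi/\Om}$. Then $\Om=1/\eps+\OO(1)$, and $\Om$ is holomorphic in $\eps$. For each large $n$ there is a value $\eps_n\approx i/n$ with $\Om(\eps_n)=-in$. At this value the multipliers are $e^{\pm2\pi i/n}$. In the Birkhoff normal form of the periodic orbit, the first resonant monomial which involves only the stable coordinate $\zeta$ is $\zeta^ne^{i\tau}$. We call its coefficient $A_n$. The precise definition is \eqref{eq:An}, and it involves only finitely many Taylor coefficients at the periodic orbit.

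\begin{theorem}\label{th:Formula}
Assume (H1) and (H2), and let $n_0$ be large enough. The series
\[
A(u)=\sum_{n\geq n_0}A_ne^{-nu}
\]
converges for large $\Re u$ and extends holomorphically to $|\Im u|<a_0$. The integral
\[
L(\Om)=\int_{-\infty}^{+\infty}A(u)e^{i\Om u}\,du
\]
converges for $n_0-1<-\Im\Om<n_0$ and continues analytically to large real $\Om$. For every $b<a_0$,
\begin{equation}\label{eq:formula}
\Ar(\eps)=4\left|L(\Om(\eps))\right|\big(1+\OO(\eps)\big)+\OO\big(e^{-2b/\eps}\big).
\end{equation}
Moreover:
\begin{enumerate}
\item If $A_n\neq0$ for a single $n\geq n_0$, then (B) holds with $m=1$.
\item Let $a_*$ be the supremum of the $\beta$ such that $A$ is holomorphic in $-a_0<\Im u<\beta$. If $a_*<2a_0$, then $a=a_*$.
\item Fix $\beta<2a_0$. For every small $\eps$ with $|L(\Om(\eps))|\geq e^{-\beta/\eps}$ there are exactly two primary homoclinic orbits, and both are transversal.
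\end{enumerate}
\end{theorem}

The proofs of Theorems \ref{th:Main} and \ref{th:Formula} are given in Section \ref{sec:Proof}. Formula \eqref{eq:formula} always holds, but it gives the leading order only when $L$ dominates the remainder. The next result provides a general setting where $a=a_0$, so that $L$ does dominate along a sequence $\eps\to0$.

\subsection{The exponent and the width of the analyticity strip}

\begin{theorem}\label{th:Strip}
Let $H=H_0(z)+\mu\eps^\eta H_1(z,\tau)$ satisfy (H1) and (H2), with $\eta\geq0$ and $\langle H_1\rangle=0$. Suppose that $g(u)=\frac{d}{du}H_1^{[1]}(\ga(u))$ has no holomorphic extension to a strip $0\leq\Im u<\beta$ with $\beta>a_0$. Then
\[
\limsup_{\eps\to0^+}\eps\log\Ar(\eps)=-a_0
\]
for all $\mu\in\RR$ outside a set of zero logarithmic capacity, and hence of zero Hausdorff dimension.
\end{theorem}

\begin{remark}
Take the pendulum, with separatrix $x_0(u)=4\arctan e^u$, and $H_1=\psi(x)f(\tau)$. Suppose that $\psi'\not\equiv0$ is real-analytic and periodic, $\langle f\rangle=0$ and $f^{[1]}\neq0$. Then the hypothesis on $g$ always holds, and $a_0$ is the width of the analyticity strip of $\psi\circ x_0$.

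Indeed, $x_0$ maps $|\Im u|<\pi/2$ conformally onto $0<\Re x<2\pi$, which proves the claim if $a_0<\pi/2$. If $g$ extended beyond $\Im u=\pi/2$, then $\psi'$ would be entire and would vanish at $\pm i\infty$, so $\psi'\equiv 0$. Thus the dependence on the strip found in \cite{GS12} persists for branch points, essential singularities and natural boundaries, down to $\eta=0$.
\end{remark}

\subsection{Systems whose separatrices always split}

\begin{theorem}\label{th:Always}
\begin{enumerate}
\item Assume (H1) and (H2), and suppose that the period maps, lifted to $\RR^2$ if necessary, extend to holomorphic automorphisms of $\CC^2$. Then (B) holds. This applies to $(x,y)\mapsto(x+hy+h^2f(x),\,y+hf(x))$ for every real entire $f$ such that $\ddot x=f(x)$ has a homoclinic loop to a saddle.
\item Let $G>0$ be real-analytic on $\TT^2$, with $\pa_\tau G\not\equiv0$ and $\iint G\sin x\,dx\,d\tau=0$. Then at least one of the two separatrices of
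\[
\ddot x=G(x,t/\eps)\sin x
\]
satisfies (B), after time is scaled as in (H1). Both do if $G$ is even in $\tau$, or if $G=G_0(x)+G_1(x)f(\tau)$.
\end{enumerate}
\end{theorem}

The second statement includes \eqref{eq:GS} with $\eta=0$ and $0<|\mu|<(1-\al)^2$. Theorems \ref{th:Strip} and \ref{th:Always} are proved in Section \ref{sec:Appl}.

\section{The Hamilton-Jacobi equation}\label{sec:HJ}

Fix $0<b<b'<a_0$. We allow complex $\eps$. We speak of the \emph{real case} when $\eps$ is real and $H$ is real for real $z$. All the constructions of Sections \ref{sec:HJ} and \ref{sec:Proof} depend holomorphically on any additional parameter, such as $\mu$, uniformly on bounded sets. Constants $K$ are independent of $\eps$ and of the integer $m$ introduced below. Constants $C$ are independent of $\eps$ but may depend on $m$.

\begin{lemma}\label{lem:normal}
There are a symplectic change of variables, periodic in $\tau$ and $\OO(\eps)$-close to the identity, and a factor $\nu(\eps)=1+\OO(\eps)$, with the following property. After making the change, subtracting a function of $\tau$ and scaling time by $\nu$, the Hamiltonian is $H_0+H_*$, where $H_*=\OO(\eps)$ has zero $2$-jet at the origin, and $\dot\tau=\Om=1/(\eps\nu)$.
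\end{lemma}

\begin{proof}
One averaging step, generated by $xY+\eps\chi_1$ with $\pa_\tau\chi_1=\langle H\rangle-H$, gives a single-valued Hamiltonian $H_0+\OO(\eps)$. Apply the implicit function theorem to $\eps^{-1}(\text{period map}-\mathrm{Id})$. This gives a periodic orbit $z_p(\tau)=\OO(\eps)$ with $z_p'=\OO(\eps^2)$.

Let $\Lambda_0$ be the linearization of the field of $H_0$ at the origin. Taking the logarithm of the monodromy, we write the fundamental matrix along $z_p$ as $\Psi(\tau)e^{\eps\tau\Lambda}$. Here $\Lambda=\Lambda_0+\OO(\eps)$ is traceless, $\Psi$ is periodic and symplectic, and $\Psi-\mathrm{Id}$ and $\Psi'$ are $\OO(\eps^2)$. We have $\Lambda=\nu Q\Lambda_0Q^{-1}$, with $Q=\mathrm{Id}+\OO(\eps)$ symplectic.

Choose a polynomial $\chi_2$ of degree two in $(\sin x,Y)$, without constant term, such that $xY+\chi_2$ generates a map with $1$-jet $z\mapsto z_p+\Psi Qz$. Its five coefficients are $\OO(\eps)$ and their $\tau$-derivatives are $\OO(\eps^2)$. Hence this map changes the Hamiltonian by $\OO(\eps)$. It makes the origin an equilibrium with linear part $\nu\Lambda_0$.
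\end{proof}

From now on the parameter is $\Om$, with $|\Om|$ large and $|\arg(i\Om)|<3\pi/4$.

Put $\xi=\tanh(u/2)$ and $v=d\xi/du=(1-\xi^2)/2$. On the local invariant curves of $H_0$, the flow is analytically linearizable. Therefore $\ga$ is a holomorphic immersion in the variable $\xi$, on the image of the strip $|\Im u|<a_0$ together with two small discs centered at $\xi=\pm1$. The components of $\pa_\xi\ga$ have no common zero. So there is a real-analytic vector $\mathbf n(\xi)$ on this domain with $\det(\pa_\xi\ga,\mathbf n)=1$. The formulas
\[
z=\ga+s\,\mathbf n,\qquad p=s+\tfrac12s^2\det(\pa_\xi\mathbf n,\mathbf n)
\]
define a symplectic immersion $(\xi,p)\mapsto z$ for small $p$. In these variables the Hamiltonian is
\[
vp+R_0(\xi,\tau)+R_1(\xi,\tau)p+R_2(\xi,p,\tau)p^2,
\]
with $R_0=\OO(\eps v^3)$, $R_1=\OO(\eps v^2)$ and $R_2=\OO(1)$. The same bounds hold for the $\tau$-derivatives.

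The momentum conjugate to $u$ is $w=vp$, and the Hamiltonian takes the form $w+\Rc(u,w,\tau)$. The graph $w=\pa_uS$ is invariant if
\begin{equation}\label{eq:HJ}
\LL S+\Rc(u,\pa_uS,\tau)=0,\qquad\LL=\Om\,\pa_\tau+\pa_u .
\end{equation}

For some $T\geq2$, this equation is defined on $\{|\Im u|\leq b'\}\cup\{|\Re u|\geq T\}$. On this set $|v|$ is comparable to $e^{-|\Re u|}$. For functions holomorphic in $u$ on a subdomain $D$, and for functions of $\tau$ alone, we use the norms
\[
\|f\|_k=\sum_{j}(1+|j|)^2\sup_{u\in D}e^{k|\Re u|}|f^{[j]}(u)|,\qquad
|f|_*=\sum_j(1+|j|)^2|f^{[j]}|.
\]
They satisfy $\|fg\|_{k+l}\leq\|f\|_k\|g\|_l$ and $|fg|_*\leq|f|_*|g|_*$. Expanding $R_2$ in powers of $p$, we obtain, for $\|w_1\|_3$ and $\|w_2\|_3$ small,
\begin{equation}\label{eq:Lip}
\begin{gathered}
\|\Rc(0)\|_3\leq K|\eps|,\qquad\Rc(w_1)-\Rc(w_2)=B\,(w_1-w_2),\\
\|B\|_1\leq K\big(|\eps|+\|w_1\|_3+\|w_2\|_3\big).
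\end{gathered}
\end{equation}
Here $B$ is the mean of $\pa_w\Rc$ on the segment from $w_1$ to $w_2$.

At the stable end we use $\zeta=e^{-u}$. There $\Rc(u,\zeta^2q,\tau)=\zeta^2N(\zeta,q,\tau)$, where
\begin{equation}\label{eq:N}
N=\sum_{k,l\geq0}N_{kl}(\tau)\zeta^kq^l,\qquad|N_{kl}|_*\leq K^{k+l},\qquad N_{00}=N_{01}=0 .
\end{equation}
Substitute a formal series $\sum_{n\geq3}S_n(\tau)\zeta^n$ in \eqref{eq:HJ}, and let $\rho_n(\tau)$ be the coefficient of $\zeta^n$ in $\Rc$. By \eqref{eq:N}, $\rho_n$ depends only on the $S_l$ with $l<n$, and
\begin{equation}\label{eq:rec}
(n-ij\Om)S_n^{[j]}=\rho_n^{[j]}.
\end{equation}
Thus each $S_n$ is meromorphic in $\Om$. At $\Om=-in$ no divisor of order less than $n$ vanishes, and we define
\begin{equation}\label{eq:An}
A_n=\rho_n^{[1]}\big|_{\Om=-in}.
\end{equation}

\section{The general case: proof of Theorems \ref{th:Main} and \ref{th:Formula}}\label{sec:Proof}

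We first state three intermediate theorems and deduce the main results from them. Fix $\theta\in(0,\pi/8)$ with $T\tan\theta<\min\{b,b'-b\}$. For $|\varphi|\leq\theta$ and large $\Om_0$, define
\begin{gather*}
D^s=\{|\Im u|<b+\tan\theta\,\Re u\}\cup\{\Re u>T\},\qquad D^u=-D^s,\\
\Pi_\varphi=\{|\Im u-\tan\varphi\,\Re u|<b\},\\
\Sigma_\varphi=\Big\{|\Om|>\Om_0,\ |\arg(i\Om)+\varphi|<\frac{\pi-\theta}2\Big\},\\
\Sigma=\bigcup_{|\varphi|\leq\theta}\Sigma_\varphi=\Big\{|\Om|>\Om_0,\ |\arg(i\Om)|<\frac{\pi+\theta}2\Big\}.
\end{gather*}
Large positive $\Om$ belong to $\Sigma_{-\theta}$, and large negative $\Om$ belong to $\Sigma_\theta$. The threshold $\Om_0$ will not depend on $m$.

\begin{theorem}\label{th:Exist}
Equation \eqref{eq:HJ} has the following solutions. For each of them, the $u$-derivative has norm $\|\cdot\|_3$ at most $K|\eps|$.
\begin{enumerate}
\item For real $\Om$ with $|\Om|>\Om_0$, solutions $S^u$ on $D^u\times\TT$ and $S^s$ on $D^s\times\TT$, which vanish as $\Re u\to-\infty$ and $\Re u\to+\infty$ respectively. For large $\Re u$ we have $S^s=\sum S_n\zeta^n$. In the real case, $w=\pa_uS^u$ and $w=\pa_uS^s$ are the unstable and stable manifolds.
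\item For $\Om\in\Sigma_\varphi$, a solution $S$ on $\Pi_\varphi\times\TT$, which is holomorphic in $\Om$ and vanishes as $\Re u\to+\infty$. For fixed $\Om$, the solutions for different $\varphi$ are analytic continuations of each other.
\end{enumerate}
\end{theorem}

For real $\Om$ we put $\mathcal D(\tau)=S^u(0,\tau)-S^s(0,\tau)$. In the real case, \eqref{eq:Lip} shows that $S^u-S^s$ is constant along a real vector field $\Om\pa_\tau+(1+\OO(\eps))\pa_u$. So on $\tau=0$ it takes the same values as $\mathcal D$. Its critical points are the primary homoclinic points, and the differences of its critical values are the enclosed areas. Hence
\begin{equation}\label{eq:area}
\Ar=\max\mathcal D-\min\mathcal D .
\end{equation}

We now define functions $M_1,M_2,\dots$ recursively, stopping at the first one which is not identically zero. For $m\geq1$ set
\[
P=2(m+1),\qquad Z=\{-in/j:\ n\geq1,\ 1\leq j\leq2P\},\qquad\widehat S=\sum_{3\leq n\leq P|\Om|}S_n\zeta^n .
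\]

\begin{theorem}\label{th:Mero}
Let $m\geq1$, and suppose that $M_j\equiv0$ for $1\leq j<m$. For $\Om\in\Sigma_\varphi\setminus Z$, the limit
\[
M_m(\Om)=\lim_{u\to\infty e^{i\varphi}}e^{im\Om u}\big(S-\widehat S\big)^{[m]}(u)
\]
exists and does not depend on $\varphi$. The function
\[
F_m(\Om)=M_m(\Om)\sinh(\pi m\Om)
\]
extends holomorphically to $\Sigma$, and $|F_m(\Om)|\leq e^{C|\Om|}$ for $|\Om|\geq\Om_0+1$. For $n>\Om_0$, the residue of $M_1$ at $-in$ is $-iA_n$.
\end{theorem}

The coordinates of Section \ref{sec:HJ} do not depend on $b$. By uniqueness in the proof of Theorem \ref{th:Exist}, decreasing $b$ or $\theta$ only restricts the solutions. Thus the functions $M_m$ obtained from different choices are continuations of each other, and we may take $b$ as close to $a_0$ as we wish.

\begin{theorem}\label{th:Real}
Let $\Om$ be real with $|\Om|>\Om_0$, and suppose that $M_j\equiv0$ for $1\leq j<m$.
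\begin{enumerate}
\item We have $|M_m(\Om)|\leq Ce^{-mb|\Om|}$ and $|\mathcal D(\tau)-\mathcal D(\tau')|\leq Ke^{-b|\Om|}$ for all $\tau,\tau'$.
\item In the real case, $|M_m(\Om)|\leq C\Ar$. Moreover, as $|\Om|\to\infty$, there is a real $\sigma=\sigma(\Om)$ such that, in the $C^2$ norm,
\begin{equation}\label{eq:D}
\mathcal D=\langle\mathcal D\rangle+2\Re\big(M_me^{im(\tau-\sigma)}\big)+\OO\big(|\eps M_m|+e^{-(m+1)b|\Om|}\big).
\end{equation}
\item In the real case, if $M_j\equiv0$ for all $j$, then $\Ar=0$.
\end{enumerate}
\end{theorem}

These three theorems are proved in Sections \ref{sec:Exist}, \ref{sec:Mero} and \ref{sec:Straight}.

\subsection{Proof of Theorem \ref{th:Main}}

Let $\Sigma'=\{|\Om|\geq\Om_0+1,\ |\arg(i\Om)|\leq\pi/2+\theta/4\}$. Let $F$ be holomorphic in $\Sigma$, with $|F|\leq e^{C|\Om|}$ for $|\Om|\geq\Om_0+1$. Suppose that $F=\OO(e^{\beta_\pm|\Om|})$ as $\Om\to\pm\infty$. The axes cut $\Sigma'$ into four sectors of opening at most $\pi/2$. The Phragm\'en-Lindel\"of principle in each of them gives
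\begin{equation}\label{eq:PL}
|F(\Om)|\leq Ce^{\beta_\pm|\Re\Om|+C|\Im\Om|}\qquad\text{for }\Om\in\Sigma',\ \pm\Re\Om\geq0 .
\end{equation}
The next lemma is classical in substance (see \cite{Lev64}).

\begin{lemma}\label{lem:type}
Let $F\not\equiv0$ be as above, and let $h_\pm=\limsup_{\Om\to\pm\infty}|\Om|^{-1}\log|F(\Om)|$. Then $h_++h_-\geq0$. For large $R$, the function $F$ has at most $CR$ zeros in $[R/2,3R]$, and
\[
\int_{R/2}^{3R}\big|\log|F(\Om)|\big|\,d\Om\leq CR^2 .
\]
\end{lemma}

\begin{proof}
Suppose that $h_++h_-<0$. By \eqref{eq:PL}, for a suitable real $c$ the function $Fe^{c\Om-iC\Om}$ is bounded in $\Im\Om\leq-\Om_0-1$ and decays exponentially along the boundary. Its logarithmic integral diverges, so $F\equiv0$.

The functions $U_R(z)=R^{-1}\log|F(Rz)|$ are subharmonic and, as $R\to\infty$, locally uniformly bounded above in $|\arg(iz)|<(\pi+\theta)/2$. Suppose that $U_{R_k}\to-\infty$ locally uniformly for some $R_k\to\infty$. For every large $\Lambda$, the function $Fe^{i\Lambda\Om}$ has modulus at most $1$ on the two boundary rays of $\Sigma'$, since $\Re(i\Om)=-|\Om|\sin(\theta/4)$ there. The same bound holds on the arcs $|\Om|=R_k$ of $\Sigma'$ for large $k$. By the maximum principle,
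\[
|F(\Om)|\leq Ce^{\Lambda(\Om_0+1-\Re(i\Om))}\qquad\text{in }\Sigma',
\]
with $C$ independent of $\Lambda$. Letting $\Lambda\to\infty$ gives $F\equiv0$, a contradiction.

By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor90}, the $U_R$ are therefore bounded in $L^1_{\mathrm{loc}}$. Hence their Riesz masses are locally bounded, which bounds the number of zeros. The Riesz decomposition then bounds $\int_{1/2}^3|U_R|$.
\end{proof}

If every $M_m$ vanishes identically, Theorem \ref{th:Real} gives (A). Otherwise, let $M_m$ be the first one that does not. Formulas \eqref{eq:area} and \eqref{eq:D} and the first statement of Theorem \ref{th:Real} give $\Ar\leq Ce^{-mb/\eps}$. So $a\geq ma_0$.

Apply Lemma \ref{lem:type} to $F_m$. The first statement of Theorem \ref{th:Real} gives $h_-\leq m(\pi-b)$, and the second gives $h_+\leq m\pi-a$. Therefore $a\leq m(2\pi-b)$ for every $b<a_0$.

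If $H$ is independent of $\eps$ and even in $\tau$, then $\eps$ and $-\eps$ define the same real system. The second statement of Theorem \ref{th:Real} then gives $h_-\leq m\pi-a$ as well, and $a\leq m\pi$.

Finally, $|F_m|e^{-\pi m\Om}\leq C\Ar$ for $\Om>0$, and $\Ar\leq1$. Since $\omega=1/\eps$ satisfies $\Om=\omega+\OO(1)$ and $d\Om/d\omega\to1$, the remaining claims follow from Lemma \ref{lem:type}. \qed

\subsection{Proof of Theorem \ref{th:Formula}}

Put $L=-M_1$. Its residue at $-in$ is $iA_n$. By Theorem \ref{th:Real} and \eqref{eq:PL} applied to $F_1$,
\[
|L(\Om)|\leq Ce^{-b|\Re\Om|+C|\Im\Om|}
\]
in $\Sigma'$, at any fixed positive distance from $i\ZZ$. For $n_0>\Om_0+2$ and $c\in(n_0-1,n_0)$, define
\begin{equation}\label{eq:inv}
A(u)=\frac1{2\pi}\int_{\Im\Om=-c}L(\Om)e^{-i\Om u}\,d\Om .
\end{equation}
This function is holomorphic in $|\Im u|<a_0$ and independent of $c$. It is $\OO(e^{-c\Re u})$ in closed substrips. By Fourier inversion, $L$ is the integral in the statement.

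For large $\Re u$, we move the line in \eqref{eq:inv} to $\Im\Om=-\infty$ and collect residues. This gives $A=\sum_{n\geq n_0}A_ne^{-nu}$, with $|A_n|\leq C^n$. Formula \eqref{eq:formula} follows from \eqref{eq:area} and \eqref{eq:D}.

If some $A_n\neq0$, then $M_1$ has a pole, so $M_1\not\equiv0$. This is the first item. Under the hypothesis of the third item, \eqref{eq:D} shows that $\mathcal D$ has exactly two critical points, both nondegenerate.

For the second item it suffices, by \eqref{eq:formula}, to prove that
\[
\limsup_{\Om\to+\infty}\Om^{-1}\log|L(\Om)|=-a_* .
\]
If $L=\OO(e^{-\beta\Om})$, then \eqref{eq:PL} shows that \eqref{eq:inv} converges for $-a_0<\Im u<\beta$. Conversely, let $0<\beta<a_*$. Tilt both ends of the line in \eqref{eq:inv} upwards inside $\Sigma'$. This shows that $A=\OO(e^{-c\Re u})$ as $\Re u\to-\infty$, uniformly for $0\leq\Im u\leq\beta$. The series gives the same bound as $\Re u\to+\infty$. So we may compute $L$ by integrating along $\Im u=\beta$, which gives $L=\OO(e^{-\beta\Re\Om})$ on $\Im\Om=-c$. The Phragm\'en-Lindel\"of principle transfers this bound to the positive real axis. \qed

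\subsection{The three solutions: proof of Theorem \ref{th:Exist}}\label{sec:Exist}

We call a segment or ray ending at $u$ \emph{admissible} for the harmonic $j\neq0$ if its points $s$ satisfy
\[
\Re\big(ij\Om(s-u)\big)\leq-|j\Om|\,|s-u|\sin(\theta/2).
\]
Integrating along admissible paths, we define a right inverse of $\LL$ by
\begin{equation}\label{eq:G}
(\GG f)^{[j]}(u)=\int^ue^{ij\Om(s-u)}f^{[j]}(s)\,ds .
\end{equation}
For $j=0$ we take the primitive which vanishes at the prescribed end. For $j\neq0$, weights $e^{k|\Re u|}$ with $0\leq k\leq3$, and large $\Om_0$, the operator \eqref{eq:G} has norm at most $K/|j\Om|$. Since $\pa_u(\GG f)^{[j]}=f^{[j]}-ij\Om(\GG f)^{[j]}$, we get
\begin{equation}\label{eq:Gbound}
\|\GG f-\langle\GG f\rangle\|_k\leq K|\eps|\,\|f\|_k,\qquad\|\pa_u\GG f\|_k\leq K\|f\|_k .
\end{equation}

We use the following rays issuing from $u$.
\begin{itemize}
\item In $D^s$, the direction is $e^{\pm i\theta}$, where $\pm$ is the sign of $j\Om$.
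\item In $D^u$, the direction is $-e^{\mp i\theta}$.
\item In $\Pi_\varphi$, the direction is $-e^{i\varphi}$ for $j>0$ and $e^{i\varphi}$ for $j<0$.
\end{itemize}
These rays are admissible and stay in the respective domains. By \eqref{eq:Lip} and \eqref{eq:Gbound}, the map $w\mapsto-\pa_u\GG\Rc(w)$ is a contraction of a ball $\|w\|_3\leq r$, with $r$ small and independent of $\Om$. Its fixed point satisfies $\|w\|_3\leq K|\eps|$, and $-\GG\Rc(w)$ solves \eqref{eq:HJ}. On $\Pi_\varphi$ the iterates are holomorphic in $\Om$, and so is their limit.

Let $\Om\in\Sigma_{\varphi_1}\cap\Sigma_{\varphi_2}$. Then $\Om\in\Sigma_\varphi$ for all $\varphi$ between $\varphi_1$ and $\varphi_2$. Likewise, a point which lies in two of the strips $\Pi_\varphi$ lies in all the intermediate ones. By Cauchy's theorem, $\GG$ is well defined on the union of the strips with $\varphi$ between $\varphi_1$ and $\varphi_2$. The fixed point on this union restricts to the fixed point on each strip, by uniqueness.

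On $\Re u>T$, the problem defining $S^s$ is invariant under $u\mapsto u+2\pi i$. So $S^s$ is holomorphic in $\zeta$. Its Taylor coefficients satisfy \eqref{eq:rec}, which has a unique solution for real $\Om$.

In the real case, uniqueness shows that $S^u$ and $S^s$ are real-analytic. On their graphs $\dot u=1+\OO(\eps)$ and $p=\OO(v^2)$. So the orbits tend to the periodic orbit in the past and in the future respectively. \qed

\subsection{Continuation in the frequency: proof of Theorem \ref{th:Mero}}\label{sec:Mero}

We must follow the expansion of $S$ at the stable end up to an order proportional to $|\Om|$, losing only a factor $e^{C|\Om|}$. The points of $Z$ are at least $(2P)^{-2}$ apart. Fix a small $\de>0$. In the next two lemmas we assume that $\Om\in\Sigma$ and $\dist(\Om,Z)\geq\de$, and $C$ may depend on $\de$.

\begin{lemma}\label{lem:formal}
We have $|S_n|_*\leq C^n$ for $n\leq P|\Om|$.
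\end{lemma}

\begin{proof}
We use a majorant argument in the spirit of \cite{Sie42}. Let $\lambda_n=\sup_jn/|n-ij\Om|\geq1$. If $n\leq|\Om|/2$, then $\lambda_n=1$. If $n\leq P|\Om|$, only the harmonics $0<|j|\leq2P$ can give a quotient larger than $1$, and for them $|n-ij\Om|\geq\de$. For each such $j$, the numbers $|n-ij\Om|$, arranged increasingly, are at least $\de,\de,1,1,2,2,\dots$. Since $\sum_{k\geq1}\log^+(X/k)\leq X$, we obtain
\[
\sum_{n\leq P|\Om|}\log\lambda_n\leq C|\Om| .
\]
Put $\ell_n=\sum_{k\leq n}k^{-1}\log\lambda_{k+2}$. Only the terms with $k\geq|\Om|/4$ contribute, so $\ell_n\leq C$ for $n+2\leq P|\Om|$.

Let $q_n=-(n+2)S_{n+2}$, so that the formal derivative in $u$ is $\zeta^2\sum q_n\zeta^n$. By \eqref{eq:rec}, $|q_n|_*$ is at most $\lambda_{n+2}$ times the norm of the coefficient of $\zeta^n$ in $N(\zeta,\sum q_k\zeta^k,\tau)$. Let $Q=\sum_{n\geq1}Q_n\zeta^n$ solve
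\[
Q=\sum_{(k,l)\neq(0,0),(0,1)}K^{k+l}\zeta^kQ^l .
\]
This series converges by the implicit function theorem.

We claim that $|q_n|_*\leq e^{n\ell_n}Q_n$. The coefficient of $\zeta^n$ in $N$ is a sum of terms containing products $q_{n_1}\cdots q_{n_l}$, with $n_i<n$ and $\sum n_i\leq n$. By induction, its norm is at most $e^{n\ell_{n-1}}Q_n$. Since $\lambda_{n+2}=e^{n(\ell_n-\ell_{n-1})}$, the claim follows.
\end{proof}

Let $\Om\in\Sigma_\varphi$. We work on the ray $u=x(1+i\tan\varphi)$, $x\geq x_0$, and call its initial point $u_0$. On this ray $|e^{-ij\Om u}|=e^{-j\kappa x}$, where
\[
\kappa=\frac{\Re(i\Om e^{i\varphi})}{\cos\varphi},\qquad1\leq|\Om|\sin(\theta/2)\leq\kappa\leq2|\Om| .
\]
Put $\Delta=S-\widehat S$.

\begin{lemma}\label{lem:boot}
There is $x_0$, depending on $m$ and $\de$ but not on $\Om$ or $\varphi$, such that $|\Delta^{[m]}(u_0)|\leq C$ and, on the ray,
\[
\big|\pa_u\big(e^{im\Om u}\Delta^{[m]}\big)\big|\leq e^{C|\Om|}e^{-x/4}.
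\]
\end{lemma}

\begin{proof}
Use the norms
\[
|f|_\sigma=\sum_j(1+|j|)^2\sup_{x\geq x_0}e^{\sigma(x-x_0)}|f^{[j]}| .
\]
By Lemma \ref{lem:formal} and \eqref{eq:N}, we can fix $x_0$ so that the majorant series of $\zeta^{-2}\pa_u\widehat S$ is small at $\zeta=e^{-x_0}$, and that of $\Rc(\pa_u\widehat S)$ is bounded there. The error $E=\LL\widehat S+\Rc(\pa_u\widehat S)$ consists of the terms of $\Rc(\pa_u\widehat S)$ of order larger than $P|\Om|$. Hence $|E|_\sigma\leq C$ for $\sigma\leq P|\Om|$.

Put $W=\pa_u\Delta$. Then $|W|_0\leq C$ and
\[
\LL\Delta=g:=-BW-E,
\]
where $B$ is a mean of $\pa_qN$, so that $|B|_1\leq C$. Therefore
\begin{equation}\label{eq:gain}
|g|_\sigma\leq C\big(1+|W|_{\sigma'}\big)\qquad\text{if }\sigma\leq\sigma'+1\text{ and }\sigma\leq P|\Om| .
\end{equation}
Also, $ij\Om\Delta^{[j]}=g^{[j]}-W^{[j]}$ gives $\sum_j(1+|j|)^2|j\Om\Delta^{[j]}(u_0)|\leq C$.

Let $0<\sigma<m\kappa$ with $\sigma\notin\kappa\ZZ$, and suppose that $|g|_\sigma<\infty$. If $j\kappa>\sigma$, we write
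\[
\Delta^{[j]}(u)=\Delta^{[j]}(u_0)e^{-ij\Om(u-u_0)}+\int_{u_0}^ue^{ij\Om(s-u)}g^{[j]}(s)\,ds .
\]
If $j\kappa<\sigma$, then $e^{ij\Om u}\Delta^{[j]}$ tends to zero. For $j\leq0$ this is because $\Delta\to0$. For $0<j<m$ the limit is $M_j(\Om)=0$, since the additional terms in $\widehat S$ decay faster than $e^{-j\kappa x}$. So in this case
\[
\Delta^{[j]}(u)=-\int_u^\infty e^{ij\Om(s-u)}g^{[j]}(s)\,ds .
\]
Both integral operators have norm at most $2/|j\kappa-\sigma|$ for the weight $e^{\sigma(x-x_0)}$. Using $W^{[j]}=g^{[j]}-ij\Om\Delta^{[j]}$, we conclude that
\begin{equation}\label{eq:step}
|W|_\sigma\leq C+\frac{C|\Om|}{\dist(\sigma,\kappa\ZZ)}\,|g|_\sigma .
\end{equation}

Let $J=\lceil\kappa\rceil$ and $\sigma_l=(l+\frac12)\kappa/J$. The step $\kappa/J$ lies in $[\frac12,1]$. Applying \eqref{eq:gain} and \eqref{eq:step} alternately, we get
\[
|g|_{\sigma_{mJ}}\leq C\prod_{l=0}^{mJ-1}\frac{C|\Om|}{\dist(\sigma_l,\kappa\ZZ)} .
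\]
The indices $l$ split into at most $2m$ runs. In each run the distances are $(i+\frac12)\kappa/J\geq(i+1)/4$, for $i=0,\dots,n-1$ and some $n$. So each run contributes at most
\[
\frac{(4C|\Om|)^n}{n!}\leq e^{4C|\Om|}.
\]
Thus $|g|_{\sigma_{mJ}}\leq e^{C|\Om|}$. The lemma follows, because $\sigma_{mJ}\geq m\kappa+\frac14$ and $\pa_u(e^{im\Om u}\Delta^{[m]})=e^{im\Om u}g^{[m]}$.
\end{proof}

By Lemma \ref{lem:boot}, the limit $M_m$ exists and $|M_m|\leq e^{C|\Om|}$ when $\dist(\Om,Z)\geq\de$. It does not depend on $\varphi$, since the vertical segments joining two rays have length $\OO(x)$. The convergence is locally uniform in $\Om$, and the limit is unchanged if the truncation order in $\widehat S$ is changed by one. Since $\de$ is arbitrary, $M_m$ is holomorphic in $\Sigma\setminus Z$.

It remains to study a point $\Om_*\in Z\cap\Sigma$. Put $s=i\Om_*>0$ and take $\varphi=0$. On a small circle around $\Om_*$, Lemma \ref{lem:boot} gives, uniformly as $u\to+\infty$,
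\[
S^{[m]}(u)=\sum_{n\leq ms+1}S_n^{[m]}e^{-nu}+M_me^{-im\Om u}+\OO\big(e^{-(ms+1/8)u}\big).
\]
The left side is holomorphic in $\Om$ inside the circle. Integrating over the circle, we obtain
\begin{equation}\label{eq:res}
\sum_{n\leq ms+1}r_ne^{-nu}+e^{-msu}f(u)=\OO\big(e^{-(ms+1/8)u}\big),
\end{equation}
where $r_n$ is the residue of $S_n^{[m]}$ at $\Om_*$ and
\[
f(u)=\frac1{2\pi i}\oint M_m(\Om)e^{-im(\Om-\Om_*)u}\,d\Om .
\]
The circle can be shrunk, so $f$ is entire of exponential type zero. Hence \eqref{eq:res} forces $r_n=0$ for $n<ms$. It also shows that $f+r_{ms}$ decays exponentially on the positive axis, where we set $r_{ms}=0$ if $ms\notin\ZZ$.

A function of type zero with this property vanishes. Indeed, its Laplace transform extends to an entire function which tends to zero at infinity. So $f\equiv-r_{ms}$.

The Taylor coefficients of $f$ are nonzero multiples of the coefficients of the principal part of $M_m$. Therefore $M_m$ has at most a simple pole at $\Om_*$, with residue $-r_{ms}$, and it has no pole unless $ms\in\ZZ$. Thus $F_m$ is holomorphic in $\Sigma$. The maximum principle extends the bound $e^{C|\Om|}$ to the discs of radius $\de$ around $Z$. For $m=1$ and $s=n$, \eqref{eq:rec} and \eqref{eq:An} give $r_n=iA_n$. \qed

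\subsection{Straightening the difference equation: proof of Theorem \ref{th:Real}}\label{sec:Straight}

We take $\Om>0$ and $\varphi=-\theta$. For $\Om<0$, take $\varphi=\theta$ and reflect the domains in the real axis. The convex domain
\[
V=\{-b-\tan\theta\,\Re u<\Im u<b-\tan\theta\,|\Re u|\}
\]
lies in $D^s\cap\Pi_{-\theta}$, and $-V$ lies in $D^u\cap\Pi_{-\theta}$. Put
\[
\Delta^+=S-S^s\ \text{ on }V,\qquad\Delta^-=S-S^u-S(-\infty)\ \text{ on }-V,
\]
where $S(-\infty)$ is the constant limit of $S$ at the left end. Up to a constant, $\mathcal D=(\Delta^+-\Delta^-)(0,\cdot)$. By \eqref{eq:Lip},
\begin{equation}\label{eq:diff}
\LL\Delta^\pm=-B^\pm\pa_u\Delta^\pm,\qquad\|B^\pm\|_1\leq K|\eps| .
\end{equation}
We give the arguments for $\Delta^+$. Those for $\Delta^-$ follow by changing the signs of $u$ and of the harmonics.

\medskip\noindent\emph{Step 1: Fourier expansion.}
On $V$, define $\GG$ by integrating from $\infty e^{-i\theta}$ if $j\leq0$, and along the segment from the vertex $ib$ if $j>0$. These paths are admissible, so \eqref{eq:Gbound} holds. The contraction principle gives a solution of $\LL\Cc=-B^+(1+\pa_u\Cc)$ with
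\begin{equation}\label{eq:C}
\|\Cc\|_1+\|\pa_u\Cc\|_1\leq K|\eps|,\qquad\|\Cc-\langle\Cc\rangle\|_1\leq K|\eps|^2 .
\end{equation}
For each $\tau$, the map $u\mapsto U=u+\Cc(u,\tau)$ is injective on $V$. Its image contains the points of $V$ at distance more than $K|\eps|$ from the boundary. In the variables $(U,\tau)$, equation \eqref{eq:diff} becomes $(\Om\pa_\tau+\pa_U)\Delta^+=0$. So the Fourier coefficients of $\Delta^+$ in these variables are $\Upsilon_je^{-ij\Om U}$, with $\Upsilon_j$ constant.

Since $\Delta^+\to0$ along $e^{-i\theta}\RR_+$, we have $\Upsilon_j=0$ for $j\leq0$. For $j>0$ we evaluate at $U=i(b-K|\eps|)$, following Lazutkin. The result, together with its analogue for $\Delta^-$, is
\begin{equation}\label{eq:Ups}
\Delta^\pm=\sum_{\pm j\geq1}\Upsilon_je^{ij\Phi^\pm},\qquad\Phi^\pm=\tau-\Om(u+\Cc^\pm),\qquad|\Upsilon_j|\leq K^{|j|}e^{-|j|b\Om},
\end{equation}
where $\Cc^+=\Cc$.

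Along the ray, $\Cc^+\to0$ and $S^s-\widehat S=\OO(|\zeta|^{P\Om})$. Induction on $j$ in the definition of $M_j$ therefore gives
\begin{equation}\label{eq:ident}
\Upsilon_1=\dots=\Upsilon_{m-1}=0,\qquad\Upsilon_m=M_m(\Om).
\end{equation}
Since $\Om\Cc^\pm$ is bounded, \eqref{eq:Ups} and \eqref{eq:ident} prove the first statement. From now on we are in the real case.

\medskip\noindent\emph{Step 2: the asymptotic formula.}
By \eqref{eq:Ups}, $|\pa_u\Delta^+|\leq Ke^{-b\Om/2}|e^{-i\Om u}|$ on $e^{-i\theta}\RR_+$. So on this ray, $B^+$ differs from $\pa_w\Rc(u,\pa_uS^s,\tau)$ by a function whose integral is exponentially small. By \eqref{eq:C} and Cauchy's theorem,
\[
\langle\Cc^+\rangle(0)=\int_0^{+\infty}\big\langle\pa_w\Rc(u,\pa_uS^s,\cdot)\big\rangle\,du+\OO(\eps^2),
\]
and this integral is real. Hence $\Phi^\pm(0,\tau)=\tau-\sigma^\pm+\OO(\eps)$ in the norm $|\cdot|_*$, with $\sigma^\pm$ real.

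Let $X=\max_{0<|j|\leq m}|\Upsilon_j|$. By \eqref{eq:Ups} and \eqref{eq:ident}, in the norm $|\cdot|_*$,
\[
\mathcal D-\langle\mathcal D\rangle=M_me^{im(\tau-\sigma^+)}-\sum_{j=-m}^{-1}\Upsilon_je^{ij(\tau-\sigma^-)}+\OO\big(\eps X+e^{-(m+1)b\Om}\big).
\]
As $\mathcal D$ is real, its negative harmonics are the conjugates of the positive ones. This first gives $X\leq2|M_m|+\OO(e^{-(m+1)b\Om})$ for small $\eps$. It then gives \eqref{eq:D}, since $|\cdot|_*$ dominates the $C^2$ norm.

\medskip\noindent\emph{Step 3: an inequality without remainder.}
Put
\[
Y^\pm=\sup_{\pm j\geq1}\big|(\Delta^\pm)^{[j]}(0)\big|,\qquad
\Nc=\sup_{j\in\ZZ}\ \sup_{u\in e^{-i\theta}\RR_+}\frac{|\pa_u(\Delta^+)^{[j]}(u)|}{(1+|j|)\Om}.
\]
On the ray, the $j$-th harmonic of the right side of \eqref{eq:diff} is at most $K\eps(1+|j|)\Om\Nc$. Integrate from infinity if $j<0$ and from $0$ if $j>0$. We find
\[
|(\Delta^+)^{[j]}|\leq K\eps\Nc\quad(j<0),\qquad|(\Delta^+)^{[j]}|\leq Y^++K\eps\Nc\quad(j>0).
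\]
Inserting this in \eqref{eq:diff} gives $\Nc\leq Y^++K\eps\Nc$, so $\Nc\leq2Y^+$. Thus, with the analogous bound for $\Delta^-$,
\begin{equation}\label{eq:wrong}
\big|(\Delta^\pm)^{[j]}(0)\big|\leq K\eps Y^\pm\qquad\text{for }\pm j\leq-1 .
\end{equation}
For $j\neq0$ we have $|\mathcal D^{[j]}|\leq\Ar$. So $Y^\pm\leq\Ar+K\eps Y^\mp$, and therefore $Y^\pm\leq2\Ar$. By \eqref{eq:Ups},
\[
\Upsilon_m=\frac1{2\pi}\int_0^{2\pi}\Delta^+\,e^{-im\Phi^+}\pa_\tau\Phi^+\Big|_{u=0}\,d\tau .
\]
The factor multiplying $\Delta^+$ has zero mean, and the sum of the moduli of its Fourier coefficients is at most $C$. Hence $|M_m|\leq CY^+\leq C\Ar$. This completes the proof of the second statement.

Finally, suppose that every $M_j$ vanishes identically. Then $\Delta^+=0$ by \eqref{eq:Ups} and \eqref{eq:ident}. So the supremum of the negative harmonics of $\mathcal D$ is $Y^-$, while by \eqref{eq:wrong} its positive harmonics are at most $K\eps Y^-$. Since $\mathcal D$ is real, $Y^-=0$. Thus $\mathcal D$ is constant and $\Ar=0$. \qed

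\section{The applications: proof of Theorems \ref{th:Strip} and \ref{th:Always}}\label{sec:Appl}

\subsection{Proof of Theorem \ref{th:Strip}}

We use potential theory in the parameter, as was done for normal forms in \cite{Per03}. The inequality $\limsup\eps\log\Ar\leq-a_0$ is contained in Theorem \ref{th:Main}.

Let $\hat g(\Om)=\int g(u)e^{i\Om u}du$. Shifting the path gives $\hat g=\OO(e^{-b|\Om|})$ for every $b<a_0$. If $\hat g=\OO(e^{-\beta\Om})$ as $\Om\to+\infty$ for some $\beta>a_0$, Fourier inversion would extend $g$ to $0\leq\Im u<\beta$. So there are $\Om_k\to+\infty$ with $\Om_k^{-1}\log|\hat g(\Om_k)|\to-a_0$.

Fix $\Om=\Om_k$ and regard $\eps$ and $\mathcal D$ as holomorphic functions of $\mu$. They are defined on discs which exhaust $\CC$ as $k\to\infty$. At $\mu=0$ we have $\eps=1/\Om_k$ and $\mathcal D=0$. By classical Melnikov theory at fixed frequency and \eqref{eq:area}, the oscillation of $\pa_\mu\mathcal D|_{\mu=0}$ is $\Om_k^{-\eta}$ times that of the Melnikov potential. The first harmonic of this potential has modulus $|\hat g(\Om_k)|/\Om_k$. So we can choose $\tau_k,\tau_k'$ such that the holomorphic function
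\[
f_k(\mu)=\frac{\mathcal D(\tau_k)-\mathcal D(\tau_k')}{\mu}
\]
satisfies $|f_k(0)|\geq\Om_k^{-\eta-1}|\hat g(\Om_k)|$.

Let $U_k=\Om_k^{-1}\log|f_k|$ and $U=\limsup U_k$. By the first statement of Theorem \ref{th:Real} and the maximum principle, $\limsup_k\sup U_k\leq-a_0$ on every disc. Also $U(0)=-a_0$.

By the Brelot-Cartan theorem \cite[Section 3.4]{Ran95}, the upper semicontinuous regularization of $U$ is subharmonic and equals $U$ outside a set of zero capacity. It attains its maximum $-a_0$ at $\mu=0$, so it is constant. For real $\mu\neq0$ outside the exceptional set, the theorem follows from $\Ar\geq|\mu f_k(\mu)|$ and $\eps\Om_k\to1$. \qed

\subsection{Proof of Theorem \ref{th:Always}}

By Ushiki's theorem \cite{Ush80}, an analytic diffeomorphism of $\RR^2$ which extends to an automorphism of $\CC^2$ has no saddle connection. This excludes (A) and proves the first statement.

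For the second, we write the system as
\[
\dot x=y,\qquad\dot y=F(x,\tau):=G\sin x,\qquad\dot\tau=\omega .
\]
Put $U=-\int_0^xF\,dx$ and $\mathcal I=\iint U_\tau U_x$. Subscripts denote derivatives, and double integrals are over $[0,2\pi]\times\TT$. We suppose that the upper separatrix satisfies (A), and we show that $\mathcal I>0$. The argument is modeled on the integral identities of Hopf type \cite{BP95} and of Mukhometov \cite{Muk77}.

\medskip\noindent\emph{Step 1: continuation to all $\omega>0$.}
Since $G>0$, the orbit $x=y=0$ is hyperbolic for every $\omega>0$. Its unstable direction has positive slope and its stable direction has negative slope. On the upper unstable branch, $y\,dy/dx=G\sin x$. So $y^2$ is comparable to $1-\cos x$ up to $x=\pi$, uniformly in $\omega$. Thus the part of this branch between $x=0$ and its first crossing of $x=\pi$ is a compact surface which depends analytically on $\omega$. The same holds for the stable branch between $x=\pi$ and $x=2\pi$.

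For large $\omega$, by (A), the two surfaces form one analytic graph $y=p(x,\tau;\omega)$, with
\begin{equation}\label{eq:Burgers}
\omega p_\tau+pp_x=F,\qquad p=0\ \text{ at }x=0,2\pi .
\end{equation}
Along the orbits of the graph, $\dot p_x=F_x-p_x^2$. These orbits are defined for all times, so $p_x^2\leq\max|F_x|$. Hence $p$, $p_x$ and $\omega p_\tau$ are bounded independently of $\omega$.

Suppose that the graph exists for all $\omega>\omega_*>0$. By these bounds, the projections of the two surfaces to $(x,\tau)$ are still immersions at $\omega_*$, and they have degree one. So both surfaces are graphs for $\omega$ near $\omega_*$. They agree at $x=\pi$ by analyticity in $\omega$. Therefore $p$ exists for all $\omega>0$.

\medskip\noindent\emph{Step 2: a positive weight.}
Let $q=p_\omega$ and $\varrho=p-\omega q$. From \eqref{eq:Burgers},
\begin{equation}\label{eq:q}
\omega q_\tau+(pq)_x=-p_\tau,\qquad\omega\varrho_\tau+(p\varrho)_x=2F .
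\end{equation}
Along a homoclinic orbit, let $J>0$ solve $\dot J=p_xJ$. Then $\frac d{dt}(\varrho J)=2FJ$. Moreover $\varrho J\to0$ as $t\to\pm\infty$, since $p_x>0$ near $x=0$ and $p_x<0$ near $x=2\pi$. The force $F$ is positive until the orbit crosses $x=\pi$ and negative afterwards. Hence $\varrho>0$ for $0<x<2\pi$.

\medskip\noindent\emph{Step 3: the identity.}
The function $W=\int_0^xp\,dx$ satisfies $\omega W_\tau+p^2/2+U=0$. Differentiating in $\tau$ once and twice,
\[
\omega W_{\tau\tau}+pp_\tau+U_\tau=0,\qquad(\omega\pa_\tau+p\,\pa_x)W_{\tau\tau}+p_\tau^2+U_{\tau\tau}=0 .
\]
Multiply the second equation by $q$, integrate by parts and use \eqref{eq:q}. There are no boundary terms, because $p$ vanishes at both ends. We get
\[
\iint W_{\tau\tau}p_\tau+\iint qp_\tau^2+\iint qU_{\tau\tau}=0 .
\]
Let $I(\omega)=\iint U_\tau p_\tau=-\iint U_{\tau\tau}p$. The last term above is $-I'$. By the first equation, $\omega\iint W_{\tau\tau}p_\tau=-\iint pp_\tau^2-I$. Therefore
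\[
\frac d{d\omega}(\omega I)=-\iint\varrho\,p_\tau^2 .
\]
As $\omega\to0$ we have $\omega I\to0$, since $p$ is bounded. By \eqref{eq:Burgers},
\[
\omega I=-\mathcal I+\frac12\iint U_{\tau x}p^2 .
\]
The last integral tends to zero as $\omega\to\infty$, because $p-\langle p\rangle=\OO(1/\omega)$. Thus
\[
\int_0^\infty\iint\varrho\,p_\tau^2\,dx\,d\tau\,d\omega=\mathcal I .
\]
If $p_\tau\equiv0$, then $F=pp_x$ does not depend on $\tau$, contrary to the hypothesis. So $\mathcal I>0$.

Time reversal maps the lower separatrix to the upper separatrix of the system with $G(x,-\tau)$, for which $\mathcal I$ has the opposite sign. So (A) for the lower separatrix implies $\mathcal I<0$, and (A) cannot hold for both. If $G$ is even in $\tau$, or if $G=G_0+G_1f$, then $\mathcal I=0$, and (A) holds for neither. Theorem \ref{th:Main} now gives the result. \qed

\end{document}
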